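\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Maximal affine area in a polytope]
{Convex bodies of maximal affine area in the cube and other three-dimensional polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the convex subset of the three-dimensional cube with the largest affine surface area, which answers a question of B\'ar\'any. More generally, we solve the obstacle problem for affine area in every three-dimensional polytope in terms of the Bloch--Wigner dilogarithm.
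\end{abstract}

\maketitle

\baselineskip=16.4pt
\parskip=3pt

\section{Introduction}\label{s1}

The maximization of affine area under an obstacle arises both in the theory of fourth order equations \cite{STW,LZ} and in discrete geometry \cite{B1,B2}. For a convex body $L\subset\R^3$ the affine surface area is
\begin{equation}\label{e101}
\Omega(L)=\int_{\partial L}\cK^{1/4}\,d\mathcal H^2,
\end{equation}
where $\cK$ is the Gauss curvature, defined almost everywhere. Given a convex body $K\subset\R^3$, we consider the problem
\begin{equation}\label{e102}
\cA(K)=\max\{\Omega(L)\,:\,L\subset K\mbox{ a convex body}\}.
\end{equation}

The planar problem was solved by B\'ar\'any \cite{B1}. Its maximizer consists of parabolic arcs away from $\partial K$. It is the limit shape of convex lattice polygons in $K$, and of random points of $K$ in convex position \cite{B1,B2}. In his 2002 ICM address, B\'ar\'any \cite[\S2]{B3} singled out the cube in $\R^3$, and called it a mystery which of its convex subsets has maximal affine surface area. See also \cite[\S6]{BBL} for the limit shape question in the cube.

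Sheng, Trudinger and Wang \cite{STW} proved that the maximizers of \eqref{e102} are $C^{1,\alpha}$, and Liu and Zhou \cite{LZ} developed the regularity theory for graphs and for a family of Monge-Amp\`ere type functionals. Bodies of elliptic type are their own maximizers \cite{S2}, and estimates of the maximal value in all dimensions are given in \cite{GHSW}. To our knowledge, neither a maximizer nor the value $\cA(K)$ has been found for any three-dimensional polytope.

Let
\[
\cD(w)=\operatorname{Im}\operatorname{Li}_2(w)+\arg(1-w)\log|w|
\]
be the Bloch--Wigner dilogarithm, and let $G=\cD(\ii)=0.91596\ldots$ be Catalan's constant. Our first result is the following.

\begin{theorem}\label{t101}
The cube $K=[-1,1]^3$ contains exactly one convex body of maximal affine surface area. Its boundary is the image of the unit sphere $S^2$ under the map
\[
s\mapsto\big(\Phi(s_2,s_3,s_1),\,\Phi(s_3,s_1,s_2),\,\Phi(s_1,s_2,s_3)\big),
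\]
where
\begin{equation}\label{e103}
\Phi(s_1,s_2,s_3)=\frac1{2G}\left[\cD\Big(\frac{s_2+\ii s_3}{1-s_1}\Big)+\cD\Big(\frac{-s_2+\ii s_3}{1-s_1}\Big)\right]
\end{equation}
and $\Phi(1,0,0)=0$. The maximal value is
\[
\cA(K)=\frac{3\sqrt2\,\pi}{\sqrt G}=13.9266\ldots.
\]
\end{theorem}

To describe the solution for other polytopes, let $z_1,\dots,z_m\in\C$ be distinct points, let $a_1,\dots,a_m\in\R^3$ be nonzero vectors, and let $b\in\R^3$. With $z=\xi+\ii\eta$, put
\begin{equation}\label{e104}
\nu(z)=b-\sum_j a_j\log|z-z_j|.
\end{equation}
We write $[\cdot,\cdot,\cdot]$ for the determinant and $\hat\C$ for the Riemann sphere. The configuration $(z_j,a_j,b)$ is called \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[(A1)] $\sum_ja_j=0$, and $a_j\times\big(b-\sum_{k\ne j}a_k\log|z_j-z_k|\big)=0$ for every $j$.
\item[(A2)] The form $[\nu,\nu_\xi,\nu_\eta]\,d\xi\wedge d\eta$ is positive on $\hat\C\setminus\{z_1,\dots,z_m\}$, and for every $j$ the component of $\nu$ orthogonal to $a_j$ has a nonsingular differential at $z_j$.
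\end{itemize}
To an admissible configuration we associate
\begin{align}
X(z)&=X_\infty+\sum_{j<k}\cD\Big(\frac{z-z_j}{z_k-z_j}\Big)\,a_j\times a_k,\label{e105}\\
W&=\sum_{j<k<l}[a_j,a_k,a_l]\,\cD\Big(\frac{z_l-z_j}{z_k-z_j}\Big),\label{e106}
\end{align}
where $X_\infty\in\R^3$ is arbitrary. We will see that $X$ parametrizes a closed convex surface.

\begin{theorem}\label{t102}
Let $K\subset\R^3$ be a convex polytope. A convex body $L\subset K$ is a maximizer of \eqref{e102} if and only if $\partial L=X(\hat\C)$ for an admissible configuration in which each $X(z_j)$ lies on a facet of $K$ with outer normal vector $a_j$. In this case $\cA(K)=3\pi W$.

The surface $\partial L$ is $C^2$, and it is real analytic away from the points $X(z_j)$. Near $X(z_j)$ its height over the facet is
\begin{equation}\label{e107}
u(y)=(1+o(1))\,\frac{q_j(y)}{2|a_j|^2\log^2|y|},\qquad y\to0,
\end{equation}
where $q_j$ is a positive definite quadratic form of determinant one. In particular $\partial L$ is not $C^{2,\alpha}$ for any $\alpha>0$.
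\end{theorem}

For an arbitrary convex body $K$, with support function $h_K$, we obtain a formula for the maximal value.

\begin{theorem}\label{t103}
For every convex body $K\subset\R^3$,
\begin{equation}\label{e108}
\cA(K)=\inf\ \frac{\pi}{\sqrt{3W}}\Big(\sum_jh_K(a_j)\Big)^{3/2},
\end{equation}
where the infimum is taken over all admissible configurations. It is attained if $K$ is a polytope.
\end{theorem}

For a general polytope, Theorem \ref{t102} reduces \eqref{e102} to explicit conditions on finitely many parameters. For the five regular polytopes we solve these conditions in Theorem \ref{t601}. For example, every tetrahedron $T$ satisfies
\begin{equation}\label{e109}
\cA(T)^2=\frac{2\pi^2}{v_3}\,|T|,
\end{equation}
where $v_3=\cD(e^{\ii\pi/3})=1.01494\ldots$ is the volume of the regular ideal tetrahedron in hyperbolic space.

Our starting point is the regularity theorem of \cite{STW}, whose counterpart for graphs is proved in \cite{LZ}. In both settings the obstacle pushes the surface in one direction only, so the upper bound for the Hessian determinant survives on the contact set. Applied after rotations of the graph, this bound excludes segments and corners. For a polytope the contact set is then finite, and we show that the reaction of the obstacle can be computed exactly. The functions $(\det D^2u)^{-1/4}$ belonging to the different rotated graphs are the components of one vector field $\nu$, and the Euler-Lagrange equation becomes
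\[
-\Delta\nu=2\pi\sum_j c_jn_j\,\delta_{z_j}\quad\mbox{on }\hat\C,\qquad c_j\ge0,
\]
where the $n_j$ are the unit outer normals of the facets.

The representation of affine maximal surfaces by harmonic maps is classical \cite{Bl,Ca}. Isolated singularities have been studied through their conformal type in \cite{GMM,AMM}. The coordinates in Section \ref{s5} are a version for closed surfaces of the partial Legendre transform, which was applied to these functionals in \cite{WZ}. We remark that our argument depends on conformal coordinates and does not extend to $\R^d$ for $d\ge4$. We treat only the variational problem, and not the associated counting problems.

The rest of the paper is arranged as follows. Section \ref{s2} collects the known results that we use. In Section \ref{s3} we show that an admissible configuration defines a convex body, and compute its affine area. In Section \ref{s4} we analyse the contact points and deduce that every maximizer in a polytope has this form. The converse is proved in Section \ref{s5}, which completes the proofs of Theorems \ref{t102} and \ref{t103}. Section \ref{s6} treats the regular polytopes and contains the proof of Theorem \ref{t101}.

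\section{Preliminaries}\label{s2}

\subsection{Affine surface area}

We recall three properties of $\Omega$; see \cite{Lu,H} and \cite[\S10.5]{S1}. It is upper semicontinuous in the Hausdorff metric, so \eqref{e102} has a maximizer. For an affine map $T$ we have $\Omega(TL)=|\det T|^{1/2}\Omega(L)$. If $f$ is the density of the absolutely continuous part of the surface area measure $S_L$ on $S^2$, then
\begin{equation}\label{e201}
\Omega(L)=\int_{S^2}f^{3/4}.
\end{equation}
The next lemma is a standard consequence.

\begin{lemma}\label{l201}
Every convex body $L$ is the limit of smooth convex bodies $L_k$ with positive Gauss curvature and $\Omega(L_k)\ge\Omega(L)$.
\end{lemma}

\begin{proof}
Let $f_k$ be the convolution of $S_L$ with the heat kernel of $S^2$ at time $1/k$. It is smooth and positive, and its first moments vanish. By the solution of the Minkowski problem \cite{N}, it is the curvature function of a smooth body $L_k$ with positive curvature. The measures $S_{L_k}$ converge weakly to $S_L$, so $L_k\to L$ after translations \cite[\S8.2]{S1}. By Jensen's inequality, $\int f_k^{3/4}\ge\int f^{3/4}$.
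\end{proof}

\subsection{Regularity of maximizers}

We use the following result of \cite{STW}, combined with the interior regularity of \cite{TW}. Its counterpart for graphs is proved in \cite{LZ}.

\begin{theorem}\label{t201}
Let $L$ be a maximizer of \eqref{e102}. Then $L$ is strictly convex and $\partial L$ is $C^1$. The part of $\partial L$ in the interior of $K$ is smooth and has positive Gauss curvature. Where this part is written as the graph of a convex function $u$, it satisfies
\begin{equation}\label{e202}
U^{ij}w_{ij}=0,\qquad w=[\det D^2u]^{-3/4},
\end{equation}
where $(U^{ij})$ is the cofactor matrix of $D^2u$.
\end{theorem}

In particular, the Gauss map of $\partial L$ is a homeomorphism onto $S^2$. If $K$ is a polytope, $L$ meets each facet in at most one point.

\subsection{The conormal field}

Let $X$ parametrize a smooth convex surface with positive curvature, oriented by its outer unit normal $N$. The second fundamental form defines a conformal structure. Let $z=\xi+\ii\eta$ be a positively oriented conformal coordinate, with $*d\xi=d\eta$ and $*d\eta=-d\xi$. Put
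\[
\nu=\cK^{-1/4}N,\qquad J=[\nu,\nu_\xi,\nu_\eta]>0.
\]
Then $\langle d\nu,dX\rangle=\mu|dz|^2$ for some $\mu>0$. Since $X_\xi$ is orthogonal to $\nu$ and $\nu_\eta$, and $X_\eta$ is orthogonal to $\nu$ and $\nu_\xi$, we have
\[
X_\xi=\frac\mu J\,\nu_\eta\times\nu,\qquad X_\eta=\frac\mu J\,\nu\times\nu_\xi,\qquad X_\xi\times X_\eta=\frac{\mu^2}J\,\nu.
\]
Hence $\cK=J^2\mu^{-2}|\nu|^{-4}$, which forces $\mu=J$. This gives Lelieuvre's formula
\begin{equation}\label{e203}
dX=\nu\times*d\nu,
\end{equation}
together with
\begin{equation}\label{e204}
\langle d\nu,dX\rangle=J|dz|^2,\qquad \cK^{1/4}\,d\mathcal H^2=J\,d\xi\,d\eta.
\end{equation}
Conversely, suppose that $\nu$ is a map with $J>0$ and that $X$ solves \eqref{e203}. The same computation shows that $X$ is an immersion with normal $\nu$ and curvature $|\nu|^{-4}$, and that \eqref{e204} holds.

On the graph of a convex function $u$ we have $\nu=\rho\,(Du,-1)$, where $\rho=[\det D^2u]^{-1/4}$. Since $w=\rho^3$ and $U^{ij}$ is divergence free,
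\[
U^{ij}w_{ij}=3\,\partial_i\big(\sqrt{\det D^2u}\;u^{ij}\rho_j\big).
\]
So \eqref{e202} says that $\rho$ is harmonic in $z$. Differentiating \eqref{e203} gives $\nu\times\Delta\nu=0$. Therefore \eqref{e202} is equivalent to
\begin{equation}\label{e205}
\Delta\nu=0.
\end{equation}

\subsection{The dilogarithm}

The following facts can be found in \cite{Z}. The function $\cD$ is continuous on $\hat\C$, real analytic away from $0,1,\infty$, and zero on $\R\cup\{\infty\}$. It satisfies
\begin{gather}
d\cD(w)=\log|w|\,d\arg(1-w)-\log|1-w|\,d\arg w,\label{e206}\\
\cD(\bar w)=\cD(1-w)=\cD(1/w)=-\cD(w).\label{e207}
\end{gather}
By \eqref{e207}, the quantity $\cD\big((z_l-z_j)/(z_k-z_j)\big)$ is alternating in $j,k,l$.

\begin{lemma}\label{l202}
Let $\nu$ be given by \eqref{e104}, with $\sum a_j=0$. The form $\nu\times*d\nu$ is exact on $\hat\C\setminus\{z_1,\dots,z_m\}$ if and only if {\rm(A1)} holds. Its primitives are then the maps \eqref{e105}.
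\end{lemma}

\begin{proof}
Since $\sum a_j=0$, the map $\nu$ is harmonic at $\infty$. Put $\ell_j=\log|z-z_j|$, $\ell_{jk}=\log|z_j-z_k|$, and $\omega_j=*d\ell_j=d\arg(z-z_j)$. By \eqref{e206},
\[
d\,\cD\Big(\frac{z-z_j}{z_k-z_j}\Big)=(\ell_j-\ell_{jk})\,\omega_k-(\ell_k-\ell_{jk})\,\omega_j .
\]
On the other hand,
\[
\nu\times*d\nu=\sum_{j\ne k}\ell_j\,\omega_k\,a_j\times a_k-\sum_k\omega_k\,b\times a_k .
\]
If $X$ is defined by \eqref{e105}, it follows that
\[
\nu\times*d\nu=dX+\sum_k\omega_k\,a_k\times\Big(b-\sum_{j\ne k}a_j\ell_{jk}\Big).
\]
The period around $z_k$ is $2\pi$ times the coefficient of $\omega_k$, and the lemma follows.
\end{proof}

\section{Admissible configurations}\label{s3}

In this section we fix an admissible configuration and call the points $z_j$ its poles. The map $X$ is continuous on $\hat\C$. Away from the poles it is a real analytic immersion satisfying \eqref{e203} and \eqref{e204}.

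\subsection{Behaviour at a pole}

After a rotation of $\R^3$ and a translation of $\C$, assume that $z_j=0$ and $a_j=ce_3$ with $c>0$. Write $\nu=(\nu',\rho)$, $X=(X',X_3)$ and $r=|z|$. Both $\nu'$ and $\rho+c\log r$ are harmonic near $0$. By (A1) and (A2),
\[
\nu'=Mz+O(r^2)
\]
with an invertible real $2\times2$ matrix $M$. Since $J=\rho\det M+O(1)$ is positive, $\det M>0$.

In components, \eqref{e203} reads
\begin{equation}\label{e301}
dX_1=\nu_2*d\rho-\rho*d\nu_2,\quad dX_2=\rho*d\nu_1-\nu_1*d\rho,\quad dX_3=\nu_1*d\nu_2-\nu_2*d\nu_1 .
\end{equation}
With $\cof M=(\det M)M^{-T}$, we obtain
\begin{equation}\label{e302}
dX'=c\log(1/r)\cof M+O(1),\qquad dX_3=-(\det M)\,r\,dr+O(r^2).
\end{equation}
Integrating along rays gives
\begin{equation}\label{e303}
\begin{split}
X'(z)-X'(0)&=c\log(1/r)\,(\cof M)z+O(r),\\
X_3(z)-X_3(0)&=-\tfrac12(\det M)\,r^2+O(r^3).
\end{split}
\end{equation}

\subsection{Convexity}

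\begin{lemma}\label{l301}
The map $X$ is a homeomorphism of $\hat\C$ onto the boundary of a strictly convex body $L$. The outer normal at $X(z)$ is $\nu(z)$ if $z$ is not a pole, and $a_j$ if $z=z_j$. The surface $\partial L$ is $C^2$ and satisfies \eqref{e107}.
\end{lemma}

\begin{proof}
The map $N=\nu/|\nu|$ extends continuously to $\hat\C$, with $N(z_j)=a_j/|a_j|$. Away from the poles it is an orientation preserving local diffeomorphism.

Near a pole, $N$ is represented by the planar map $\nu'/\rho$. This map has an isolated zero at $0$, of degree $\operatorname{sign}\det M=1$, and its Jacobian is positive elsewhere. So every small value is taken exactly once near $0$. Thus $N:\hat\C\to S^2$ is a local homeomorphism, and hence a homeomorphism.

Let $e\in S^2$, and let $z$ be a maximum point of $\langle e,X\rangle$. We claim that $N(z)=e$. If $z$ is not a pole, then $N(z)=\pm e$, and the sign is positive because $\langle\nu,d^2X\rangle=-J|dz|^2$. If $z$ is a pole, \eqref{e303} shows that $\langle e,X\rangle$ can have a local maximum there only for $e=e_3$. This proves the claim.

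Let $L$ be the convex hull of $X(\hat\C)$. By the claim, the supporting plane of $L$ with outer normal $e$ meets $L$ only at $X(N^{-1}(e))$. As $X$ is not constant, $L$ is a strictly convex body and $\partial L=X(\hat\C)$. If a boundary point had two unit normals, it would have an arc of them, and $X$ would be constant on an arc. This is impossible, since $X$ is an immersion outside a finite set. Hence $X$ is injective and $\partial L$ is $C^1$.

Near a pole put $y=X'(z)-X'(0)$ and $u(y)=X_3(0)-X_3(z)$. By \eqref{e303}, $\log|y|/\log r\to1$, and
\[
u(y)=(1+o(1))\,\frac{|M^Ty|^2}{2c^2(\det M)\log^2|y|}.
\]
This is \eqref{e107}. Finally, $Du=\nu'/\rho$ and $d(\nu'/\rho)=O(1/\rho)$, while $(dX')^{-1}=O(1/\rho)$ by \eqref{e302}. So $D^2u=O(\rho^{-2})\to0$, and $u$ is $C^2$.
\end{proof}

Since $D^2u(0)=0$, the expansion \eqref{e107} rules out $u\in C^{2,\alpha}$.

\subsection{The affine area}

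\begin{lemma}\label{l302}
The body $L$ of Lemma \ref{l301} satisfies
\begin{equation}\label{e304}
\sum_ja_j\otimes X(z_j)=W\,I,\qquad \Omega(L)=\pi\sum_jh_L(a_j)=3\pi W .
\end{equation}
In particular $W>0$, and the vectors $a_j$ span $\R^3$.
\end{lemma}

\begin{proof}
Insert \eqref{e105} into the first sum. The term $X_\infty$ drops out because $\sum a_j=0$. The dilogarithms are alternating in their three indices, and
\[
a_j\otimes(a_k\times a_l)+a_k\otimes(a_l\times a_j)+a_l\otimes(a_j\times a_k)=[a_j,a_k,a_l]\,I .
\]
This proves the first identity.

By \eqref{e204} and \eqref{e205}, $d\langle X,*d\nu\rangle=2J\,d\xi\wedge d\eta$. Apply Stokes' theorem outside small discs about the poles. Near $z_j$ we have $*d\nu=-a_j\,d\arg(z-z_j)+O(1)$, and $X$ is continuous. Letting the radii tend to zero, we obtain
\[
2\Omega(L)=2\pi\sum_j\langle a_j,X(z_j)\rangle .
\]
By Lemma \ref{l301}, $\langle a_j,X(z_j)\rangle=h_L(a_j)$. The trace of the first identity completes the proof.
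\end{proof}

\section{Contact points}\label{s4}

Let $K$ be a polytope and let $L$ be a maximizer of \eqref{e102}. By Theorem \ref{t201} the contact set $\partial L\cap\partial K$ is finite. Its complement in $\partial L$ is a Riemann surface, on which $\nu$ is harmonic.

Fix a contact point $p$, and rotate the coordinates so that the outer normal of its facet is $e_3$. Write $\nu=(\nu_1,\nu_2,\rho)$. Since $\partial L$ is $C^1$, near $p$ we have
\begin{equation}\label{e401}
\rho>0,\qquad |\nu_1|+|\nu_2|=o(\rho)\quad\mbox{as }X\to p .
\end{equation}

\subsection{The conformal type}

\begin{lemma}\label{l401}
A punctured neighbourhood of $p$ in $\partial L$ is conformally equivalent to a punctured disc, with $p$ corresponding to the puncture.
\end{lemma}

\begin{proof}
Suppose not. By the uniformization of doubly connected surfaces, a punctured neighbourhood of $p$ then has positively oriented conformal coordinates $(\sigma,\vartheta)\in(0,2\sigma_0)\times S^1$, with $X\to p$ uniformly as $\sigma\to0$.

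The integral $\int\rho\,d\vartheta$ is an affine function of $\sigma$. As $\rho>0$, it follows that $\rho(\sigma,\cdot)$ is bounded in $L^1(S^1)$ for $0<\sigma\le\sigma_0$. For $\psi\in C^2(S^1)$ we have
\[
\frac{d^2}{d\sigma^2}\int\psi\rho\,d\vartheta=-\int\psi''\rho\,d\vartheta .
\]
Integrating from $\sigma_0$, we obtain
\begin{equation}\label{e402}
\Big|\int\psi\,\rho_\sigma\,d\vartheta\Big|\le C\|\psi\|_{C^2}\qquad\mbox{for }0<\sigma\le\sigma_0 .
\end{equation}

By \eqref{e401}, $\int|\nu_2|\,d\vartheta\to0$ as $\sigma\to0$. Hence the Fourier coefficients of $\nu_2$ in $\vartheta$ vanish at $\sigma=0$, and $\nu_2$ extends by odd reflection to a harmonic function on $|\sigma|<2\sigma_0$. It is not identically zero, since the Gauss map is open. By uniqueness for the Cauchy problem, there is an arc of $\{\sigma=0\}$ on which $\partial_\sigma\nu_2\ne0$.

Let $\phi\ge0$ be a smooth nonzero function of $\vartheta$, compactly supported in this arc, and put $F(\sigma)=\int\phi\rho\,d\vartheta$. The first formula in \eqref{e301} is valid here, and gives
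\[
\int\phi\,\rho\,\partial_\sigma\nu_2\,d\vartheta=\int\phi\,\nu_2\,\rho_\sigma\,d\vartheta+\int\phi'\,(X_1-p_1)\,d\vartheta .
\]
The last integral tends to zero with $\sigma$. So does the middle one, by \eqref{e402} and the bound $\|\phi\,\nu_2(\sigma,\cdot)\|_{C^2}=O(\sigma)$. On the support of $\phi$, the derivative $\partial_\sigma\nu_2$ has a fixed sign and stays away from zero for small $\sigma$. Therefore $F(\sigma)\to0$. By \eqref{e402}, $F'$ is bounded, and so
\[
F(\sigma)=O(\sigma).
\]

On the other hand, $|\nu_2|\ge\sigma/C$ on the support of $\phi$. By \eqref{e401}, $\rho/\sigma\to\infty$ uniformly there. Hence $F(\sigma)/\sigma\to\infty$, a contradiction.
\end{proof}

\subsection{The reaction of the obstacle}

\begin{lemma}\label{l402}
Let $z$ be a conformal coordinate with $z=0$ at $p$. Then $\nu_1$, $\nu_2$ and $\rho+c\log|z|$ extend harmonically to $0$, for some $c\ge0$. Moreover $(\nu_1,\nu_2)$ vanishes at $0$ and has a nonsingular differential there.
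\end{lemma}

\begin{proof}
The statement on $\rho$ is B\^ocher's theorem for positive harmonic functions. By \eqref{e401}, $\nu_1$ and $\nu_2$ are $o(\log(1/|z|))$, so their singularities are removable.

If $c=0$, they vanish at $0$ by \eqref{e401}. If $c>0$, the period of $dX_1=\nu_2*d\rho-\rho*d\nu_2$ around $0$ is $-2\pi c\,\nu_2(0)$. Since $X$ is single valued, $\nu_2(0)=0$. In the same way $\nu_1(0)=0$.

Let $e\ne0$ be a horizontal vector. The zero set of the harmonic function $\langle\nu,e\rangle$ near $0$ is the preimage, under the Gauss map, of an arc of a great circle. The Gauss map is a homeomorphism, so this set is a simple arc through $0$. At a critical zero of a nonconstant harmonic function, at least four nodal arcs meet. Hence $d\langle\nu,e\rangle\ne0$ at $0$, for every such $e$.
\end{proof}

\begin{lemma}\label{l403}
We have $\partial L=X(\hat\C)$ for an admissible configuration in which each $X(z_j)$ lies on a facet of $K$ with outer normal vector $a_j$.
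\end{lemma}

\begin{proof}
By Lemma \ref{l401}, the conformal structure extends over the contact points. Then $\partial L$ is a compact Riemann surface of genus zero. Choose an orientation preserving conformal homeomorphism $X:\hat\C\to\partial L$ such that $X(\infty)$ is not a contact point.

Let $z_1,\dots,z_m$ correspond to the contact points at which the constant $c=c_j$ of Lemma \ref{l402} is positive. Put $a_j=c_jn_j$, where $n_j$ is the unit outer normal of the facet. The map $\nu+\sum a_j\log|z-z_j|$ is harmonic on $\C$, and equals $(\sum a_j)\log|z|+O(1)$ near $\infty$. By Liouville's theorem it is a constant $b$, and $\sum a_j=0$. Now \eqref{e203} and Lemma \ref{l202} give (A1) and \eqref{e105}.

It remains to check (A2). We have $J>0$ away from the contact points, and the condition at the poles is contained in Lemma \ref{l402}. At a contact point with $c=0$, the minimum principle gives $\rho(0)>0$. Then
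\[
J(0)=\rho(0)\det d(\nu_1,\nu_2)(0)\ne0,
\]
and so $J(0)>0$ by continuity.
\end{proof}

\section{Maximality}\label{s5}

The functional \eqref{e101} is not known to be concave in any fixed parametrization of all closed convex surfaces, so the Euler-Lagrange equation alone does not imply maximality. We prove it by a calibration, which does not use Theorem \ref{t201}.

\begin{lemma}\label{l501}
For every admissible configuration and every convex body $L'\subset\R^3$,
\begin{equation}\label{e501}
\Omega(L')\le\frac{\pi}{\sqrt{3W}}\Big(\sum_jh_{L'}(a_j)\Big)^{3/2}.
\end{equation}
Equality holds for the body $L$ of Lemma \ref{l301}.
\end{lemma}

\begin{proof}
The last statement follows from \eqref{e304}. By Lemma \ref{l201} we may assume that $L'$ is smooth with positive curvature. After a rotation, no $a_j$ is vertical. The highest and the lowest point of $L$ then do not correspond to poles. We call them the tips, and denote their heights by $t_+$ and $t_-$.

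\emph{Step 1: Coordinates on $\partial L$.}
Away from the tips and the poles, write
\[
t=X_3,\qquad(\nu_1,\nu_2)=\lambda\,e(\theta),\qquad e(\theta)=(\cos\theta,\sin\theta),\quad\lambda>0 .
\]
The functions $\theta$ and $t$ extend continuously to $z_j$, with values $\theta_j$ and $t_j$, and
\[
a_j=(\lambda_je(\theta_j),\,a_{j3}),\qquad\lambda_j>0 .
\]
The horizontal slices of $L$ are strictly convex and $C^1$. Hence $(\theta,t)$ maps $\partial L$, without the tips, bijectively onto $S^1\times(t_-,t_+)$.

The last formula in \eqref{e301} gives
\begin{equation}\label{e502}
dt=\lambda^2*d\theta,\qquad *dt=-\lambda^2d\theta .
\end{equation}
Since $dt\ne0$, the pair $(\theta,t)$ is a positively oriented system of coordinates away from the tips and the poles. The harmonicity of $\lambda e(\theta)$ implies $\Delta\lambda=\lambda|\nabla\theta|^2$. Therefore
\begin{equation}\label{e503}
*d\lambda=\lambda^{-2}\lambda_\theta\,dt-\lambda^2\lambda_t\,d\theta,\qquad d*d\lambda=\lambda^{-1}d\theta\wedge dt .
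\end{equation}

\emph{Step 2: Coordinates on $\partial L'$.}
Choose $\kappa>0$ and $\beta\in\R$ so that $t\mapsto\kappa t+\beta$ maps $[t_-,t_+]$ onto the range of heights of $L'$. Let $g(\cdot,t)$ be the support function of the slice of $L'$ at height $\kappa t+\beta$. It is smooth on $S^1\times(t_-,t_+)$, and
\[
R:=g+g_{\theta\theta}>0,\qquad T:=-g_{tt}>0 .
\]

If $\kappa=1$ and $\beta=0$, then $\partial L'$ is parametrized by $Y=(g\,e+g_\theta\,e',\,t)$, with normal vector $n=(e,-g_t)$. We have $\langle dn,dY\rangle=R\,d\theta^2+T\,dt^2$, and the area element is $R|n|\,d\theta\,dt$. Hence the Gauss curvature is $T/(R|n|^4)$. The general case follows by a vertical dilation, and we obtain
\begin{equation}\label{e504}
\begin{split}
\Omega(L')&=\kappa^{1/2}\int R^{3/4}T^{1/4}\,d\theta\,dt\\
&\le\frac34\,\kappa^{1/2}\int\Big(\frac R\lambda+\frac{\lambda^3T}3\Big)\,d\theta\,dt,
\end{split}
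\end{equation}
by the inequality of arithmetic and geometric means.

\emph{Step 3: Integration by parts.}
Consider the $1$-form
\[
\omega=g*d\lambda+\lambda^{-1}g_\theta\,dt+\tfrac13\lambda^3g_t\,d\theta .
\]
By \eqref{e503}, the terms with first derivatives of $g$ cancel in $d\omega$, and
\[
d\omega=\Big(\frac R\lambda+\frac{\lambda^3T}3\Big)\,d\theta\wedge dt .
\]
We apply Stokes' theorem on $\hat\C$, outside discs of conformal radius $r$ about the tips and the poles.

Near a tip, $\lambda$ is comparable to $r$ and $|t-t_\pm|$ is comparable to $r^2$. Also $|d\lambda|\le C$, $|dt|\le Cr$ and $|d\theta|\le C/r$. The functions $g$ and $g_\theta$ are bounded, and $|g_t|\le Cr^{-2}$ because $g$ is concave in $t$. So $\omega$ is bounded, and the boundary integral tends to zero.

Near $z_j$, the derivatives of $g$ are bounded, $\lambda$ is comparable to $\log(1/r)$, and $|dt|\le C\log(1/r)$ by \eqref{e302}. In view of \eqref{e502}, the last two terms of $\omega$ are $O(\log^2r)$, so they do not contribute in the limit. For the first term we use
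\[
*d\lambda=\langle e(\theta),*d(\nu_1,\nu_2)\rangle=-(\lambda_j+o(1))\,d\arg(z-z_j)+O(1).
\]
Letting $r\to0$, we conclude that
\begin{equation}\label{e505}
\int\Big(\frac R\lambda+\frac{\lambda^3T}3\Big)\,d\theta\,dt=2\pi\sum_j\lambda_j\,g(\theta_j,t_j).
\end{equation}

\emph{Step 4: Conclusion.}
By the definition of $g$,
\[
\lambda_j\,g(\theta_j,t_j)+a_{j3}(\kappa t_j+\beta)\le h_{L'}(a_j).
\]
We have $\sum a_{j3}=0$, and $\sum a_{j3}t_j=W$ by \eqref{e304}. Define $\tau>0$ by $\sum h_{L'}(a_j)=3\tau W$. Then \eqref{e504} and \eqref{e505} give
\[
\Omega(L')\le\frac{3\pi}2\,\kappa^{1/2}(3\tau-\kappa)\,W\le3\pi\tau^{3/2}\,W,
\]
since the middle expression is largest at $\kappa=\tau$. This is \eqref{e501}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t102}]
Necessity is Lemma \ref{l403}. Conversely, let $L\subset K$ be given by a configuration as in the theorem. Then $h_L(a_j)=h_K(a_j)\ge h_{L'}(a_j)$ for every convex body $L'\subset K$. By Lemma \ref{l501}, $\Omega(L')\le\Omega(L)$. The remaining statements are contained in Lemmas \ref{l301} and \ref{l302}.
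\end{proof}

\begin{proof}[Proof of Theorem \ref{t103}]
By Lemma \ref{l501}, $\cA(K)$ does not exceed the infimum. If $K$ is a polytope, the configuration of a maximizer gives equality.

In general, place the origin in the interior of $K$, and choose a polytope $P$ with $K\subset P\subset(1+\varepsilon)K$. For the configuration of a maximizer in $P$, the expression in \eqref{e108} is at most
\[
\cA(P)\le(1+\varepsilon)^{3/2}\cA(K).
\]
Now let $\varepsilon\to0$.
\end{proof}

\section{Regular polytopes}\label{s6}

\subsection{Reflection symmetry}

The proof of the next lemma uses Blaschke's observation that Steiner symmetrization does not decrease affine area \cite{Bl,H}.

\begin{lemma}\label{l601}
If a polytope $K$ is symmetric about a plane, then so is every maximizer $L$ of \eqref{e102}.
\end{lemma}

\begin{proof}
Let the plane be $\{x_3=0\}$. Write $L=\{-f_-(x')\le x_3\le f_+(x')\}$ over its projection, and put
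\[
f=\tfrac12(f_++f_-),\qquad\ell=\tfrac12(f_+-f_-).
\]
The body $L_0=\{|x_3|\le f(x')\}$ lies in the convex hull of $L$ and its mirror image, and so $L_0\subset K$.

Outside a finite set, $f_\pm$ are smooth in the interior of the projection and have negative definite Hessians. Moreover
\[
\Omega(L)=\int[\det D^2f_+]^{1/4}+\int[\det D^2f_-]^{1/4},\qquad\Omega(L_0)\ge2\int[\det D^2f]^{1/4}.
\]
The function $\det^{1/4}$ is strictly concave on negative definite $2\times2$ matrices. Since $L$ is a maximizer, it follows that $L_0$ is a maximizer and that $D^2f_+=D^2f_-$ outside the finite set. Thus $\ell$ is affine, and $L$ and its mirror image are the images of $L_0$ under the maps $x\mapsto x\pm\ell(x')e_3$.

By Lemmas \ref{l403} and \ref{l302}, $L_0$ touches a facet whose outer normal $n$ has $n_3\ne0$. Let $p$ be the contact point. As $L$ and its mirror image lie in $K$,
\[
\langle n,x\rangle\pm n_3\,\ell(x')\le\langle n,p\rangle\qquad\mbox{for all }x\in L_0 .
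\]
Taking $x=p$ gives $\ell(p')=0$. Then $n+n_3(D\ell,0)$ is an outer normal of $L_0$ at $p$. Since $\partial L_0$ is $C^1$, this vector is a multiple of $n$, and the third components show that it equals $n$. Hence $\ell=0$.
\end{proof}

\subsection{The five regular polytopes}

We identify $\hat\C$ with $S^2$ by an orientation preserving stereographic projection. Since $\sum a_j=0$, replacing the distances in \eqref{e104} by chordal distances changes only the constant $b$.

\begin{theorem}\label{t601}
Let $K$ be a regular polytope circumscribed about the unit sphere, with unit outer facet normals $n_1,\dots,n_m$. Let $W_0$ be the sum \eqref{e106} with $a_j=n_j$ and with poles at the points $n_j\in S^2$. Then $K$ contains exactly one maximizer. It is centred at the origin, and is given by \eqref{e105} with
\begin{equation}\label{e601}
\nu(s)=-c\sum_jn_j\log|s-n_j|,\qquad c=\sqrt{\frac m{3W_0}} .
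\end{equation}
The maximal value is $\cA(K)=\pi mc$.
\end{theorem}

\begin{proof}
Let $L$ be a maximizer. The symmetry group $\Gamma$ of $K$ is generated by reflections, so it preserves $L$ by Lemma \ref{l601}. The reflections act anticonformally on the Riemann sphere $\partial L$.

Let $\mathcal C$ be a fundamental cone of $\Gamma$. Both $S^2\cap\mathcal C$ and $\partial L\cap\mathcal C$ are triangles whose sides are fixed by the three generating reflections. By the Riemann mapping theorem there is a conformal map of the first onto the second which preserves each edge of the cone $\mathcal C$. By Schwarz reflection it extends to a $\Gamma$-equivariant conformal homeomorphism $X:S^2\to\partial L$.

The configuration of $L$ has at least one pole, and $\Gamma$ is transitive on the facets. So every facet carries a pole, and $a_j=cn_j$ with a common constant $c>0$. The contact point of a facet is fixed by the stabilizer of that facet, so it is the point $n_j$. This point lies on an edge of a fundamental cone, and hence $X(n_j)=n_j$. Therefore
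\[
\nu(s)=b-c\sum_jn_j\log|s-n_j| .
\]
By equivariance $b$ is fixed by $\Gamma$, so $b=0$.

By \eqref{e304}, $\Omega(L)=\pi mc=3\pi c^3W_0$, which determines $c$. Formula \eqref{e105} now determines $L$ up to a translation, and the translation is fixed by $X(n_1)=n_1$.
\end{proof}

For the regular tetrahedron we compute $W_0$ as follows. By \eqref{e304}, $W_0$ does not depend on the centre of the stereographic projection, so we may let this centre tend to $n_4$. The terms of \eqref{e106} involving $n_4$ tend to zero, and the other three poles tend to the vertices of an equilateral triangle. Since $|[n_1,n_2,n_3]|=4/(3\sqrt3)$ and $W_0>0$, we obtain
\[
W_0=\frac{4v_3}{3\sqrt3},\qquad\cA(K)^2=\frac{16\sqrt3\,\pi^2}{v_3}.
\]
The volume of $K$ is $8\sqrt3$, so \eqref{e109} follows by affine covariance.

\subsection{The cube}

\begin{proof}[Proof of Theorem \ref{t101}]
By Theorem \ref{t601} the maximizer is unique. As $|s\mp e_k|^2=2(1\mp s_k)$, formula \eqref{e601} becomes
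\begin{equation}\label{e602}
\nu(s)=c\,(\artanh s_1,\,\artanh s_2,\,\artanh s_3).
\end{equation}
The function $\zeta=(s_3+\ii s_2)/(1-s_1)$ is a positively oriented stereographic coordinate on $S^2$. In this coordinate
\[
\nu_1=c\log|\zeta|,\qquad\nu_2=c\,\big(\log|1-\ii\zeta|-\log|1+\ii\zeta|\big).
\]
By \eqref{e203} and \eqref{e206},
\[
dX_3=\nu_1*d\nu_2-\nu_2*d\nu_1=c^2\,d\big(\cD(\ii\zeta)-\cD(-\ii\zeta)\big).
\]
On the circle $\{s_3=0\}$, the function $X_3$ vanishes by symmetry, and $\ii\zeta$ is real. Hence
\[
X_3=c^2\big(\cD(\ii\zeta)-\cD(-\ii\zeta)\big).
\]
At $s=e_3$ we have $\zeta=1$ and $X_3=1$, so $2Gc^2=1$. By \eqref{e207}, $X_3=\Phi(s_1,s_2,s_3)$. The other two components follow by cyclic symmetry. Finally,
\[
\cA(K)=6\pi c=\frac{3\sqrt2\,\pi}{\sqrt G}.\qedhere
\]
\end{proof}

\begin{remark}
The admissibility of \eqref{e602} can also be checked directly. At $\pm e_k$, the two components of $\nu$ orthogonal to $e_k$ vanish and have independent differentials. Elsewhere, the density of $J\,d\xi\wedge d\eta$ with respect to the area form of $S^2$ is
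\[
c^3\prod_k(1-s_k^2)^{-1}\,\sum_ks_k(1-s_k^2)\artanh s_k>0 .
\]
So the maximality of the surface \eqref{e103} and the value of $\cA(K)$ follow from Sections \ref{s3} and \ref{s5}, independently of Theorem \ref{t201}.
\end{remark}

\begin{remark}
By affine covariance, Theorem \ref{t101} gives the sharp inequality
\[
\Omega(L)^2\le\frac{9\pi^2}{4G}\,w_1w_2w_3
\]
for every convex body $L\subset\R^3$ whose widths in the coordinate directions are $w_1,w_2,w_3$. For the unit cube of \cite{B3}, the maximal affine surface area is $3\pi/(2\sqrt G)=4.9238\ldots$.
\end{remark}

\end{document}
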